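\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\dd}{\,{\rm d}}

\title[Second order regularity of harmonic map heat flows]{Second order regularity of harmonic map heat flows into $CAT(0)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that harmonic maps and their heat flows from a Riemannian domain into an arbitrary $CAT(0)$ space have a square integrable Hessian, and that they satisfy the Bochner inequality with the full Hessian term. For $C^{1,1}$ boundary data they are Lipschitz, and of class $W^{2,2}$, up to the boundary. The exponent $2$ is optimal.
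\end{abstract}

\maketitle

\section{Introduction}

Eells and Sampson \cite{ES64} and Hamilton \cite{Ham75} showed that the harmonic map heat flow into a nonpositively curved manifold $(Y,g_Y)$ is smooth, up to the boundary when the data are smooth. Their estimates come from the Bochner inequality
\begin{equation}\label{eq:classical}
\tfrac12(\Delta-\partial_t)|du|^2\gs|\nabla du|^2+\ip{\Ric}{u^*g_Y}.
\end{equation}
Since the work of Gromov and Schoen \cite{GS92}, much of this theory has been carried over to $CAT(0)$ targets. For a general target, however, it stops at first derivatives. This paper supplies the second derivatives.

We first fix the setting. Let $(M,g)$ be a complete Riemannian manifold of dimension $n\gs2$ with Ricci curvature bounded below. Let $\Omega\subset M$ be a bounded domain, and let $(Y,d_Y)$ be a complete $CAT(0)$ space. The squared metric derivative of a locally Lipschitz map $f:\Omega\to Y$ is almost everywhere a quadratic form $\pi_f$. We put
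$$e_f:={\rm tr}\,\pi_f,\qquad E[f]:=\int_\Omega e_f\dd x.$$
Korevaar and Schoen \cite{KS93} defined this energy on a Sobolev space $W^{1,2}(\Omega,Y)$. Given $u^0\in W^{1,2}(\Omega,Y)$, Mayer \cite{May98} and Jost \cite{Jost98} constructed the $L^2$ gradient flow $u^t=u(\cdot,t)$ of $E/2$ among the maps with the boundary values of $u^0$. This is the \emph{harmonic map heat flow} starting from $u^0$. Its stationary solutions are the harmonic maps.

Harmonic maps are locally Lipschitz \cite{KS93}, and so are the flows, by Zhang--Zhu \cite{ZZ26}; see also \cite{LSSW26,LW26}, and \cite{MS22,Gig23,HZZ26} for $RCD$ sources. Serbinowski \cite{Ser94} proved H\"older continuity of harmonic maps at the boundary. For flows from $RCD$ domains with Lipschitz boundary data, Liu--Zhang--Zhu \cite{LZZ26} recently obtained $C^{1-\epsilon}$ regularity and a Lipschitz bound with a logarithmic loss. They showed that for such data the loss cannot be avoided.

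Two questions remain. Does $u$ have second derivatives for which \eqref{eq:classical} holds? And for which data does the regularity extend to the boundary? In the $RCD$ setting, Mondino and Semola \cite{MS22} note that no Hessian is available for maps into $CAT(0)$ spaces, and Gigli \cite{Gig23} asks for a Bochner formula for maps that are not harmonic. We answer these questions for smooth sources.

Let $S\Omega$ be the unit tangent bundle, with the measure ${\rm d}\mu={\rm d}x\dd V$, where ${\rm d}V$ is the uniform probability measure on each fibre. For $\theta=(x,V)\in S\Omega$, let $m_h(\theta)$ be the midpoint of $f(\exp_x(hV))$ and $f(\exp_x(-hV))$. We set
\begin{equation}\label{eq:Gh}
G_h(\theta)=G^f_h(\theta):=\frac{2}{h^2}\,d_Y\big(f(x),m_h(\theta)\big).
\end{equation}

\begin{defn}\label{def}
(1) A continuous map $f$ \emph{has a Hessian in $L^2_{\rm loc}$} if the limit
$$B(\theta):=\lim_{h\to0^+}\frac2{h^2}\log_{f(x)}m_h(\theta)$$
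exists in the tangent cone $T_{f(x)}Y$ for almost every $\theta$, if $|B|\in L^2_{\rm loc}(S\Omega)$, and if the convergence also holds in $L^2_{\rm loc}(S\Omega)$.

(2) A map $\psi$ from a closed Riemannian manifold into $Y$ is \emph{of class $C^{1,1}$} if it is Lipschitz and $G_h^\psi$ is bounded uniformly in $\theta$ and $h$.
\end{defn}

For a smooth map into a manifold, $B(x,V)=\nabla df(V,V)$, and
$$c_n\int|B|^2\dd V=2|\nabla df|^2+|{\rm tr}\,\nabla df|^2,\qquad c_n:=n(n+2).$$
Along the flow we therefore define
\begin{equation}\label{eq:norm}
|\nabla du|^2:=\frac{c_n}2\int|B|^2\dd V-\frac12|\partial_tu|^2,
\end{equation}
where $|\partial_tu|$ is the metric speed in time. This is the classical quantity when $Y$ is a manifold.

\begin{theorem}\label{thm:main}
Let $u$ be the harmonic map heat flow starting from a map $u^0\in W^{1,2}(\Omega,Y)$ with bounded image. Write $\pi$ and $e$ for $\pi_{u^t}$ and $e_{u^t}$.
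\begin{itemize}
\item[(1)] For almost every $t$, the map $u^t$ has a Hessian in $L^2_{\rm loc}$. Moreover $|B|\in L^2_{\rm loc}(S\Omega\times(0,\infty))$, and almost everywhere
$$|\nabla du|^2\gs n\int|B|^2\dd V\gs\frac1n|\partial_tu|^2.$$
\item[(2)] In the sense of distributions on $\Omega\times(0,\infty)$,
\begin{equation}\label{eq:bochner}
\tfrac12(\Delta-\partial_t)e\gs|\nabla du|^2+\ip{\Ric}{\pi}.
\end{equation}
\item[(3)] Suppose that $\partial\Omega$ is smooth and that the trace of $u^0$ is a map $\psi:\partial\Omega\to Y$ of class $C^{1,1}$. Then $u$ is Lipschitz on $\overline\Omega\times[t_0,\infty)$ for every $t_0>0$.
\item[(4)] Under the assumptions of {\rm(3)}, for every $t_0>0$,
$$\operatorname*{ess\,sup}_{t\gs t_0}\int_\Omega|\nabla du|^2\dd x<\infty.$$
\end{itemize}
\end{theorem}

The Hessian has no singular part: along almost every geodesic it controls all second differences of $u$, see \eqref{eq:domination}.

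Our second theorem concerns maps that solve no equation. Call a nonnegative function $\tau\in L^2(\Omega)$ a \emph{tension bound} for $f$ if
$$E[v]\gs E[f]-2\int_\Omega\tau\,d_Y(f,v)\dd x$$
for all $v\in W^{1,2}(\Omega,Y)$ with the boundary values of $f$. The tension bounds form a closed convex subset of $L^2(\Omega)$. When it is not empty, we denote its element of least norm by $|\Delta f|$. For smooth maps this is the length of the tension field; compare the Laplacian of Gigli and Nobili \cite{GN21}. We define $|\nabla df|^2$ by \eqref{eq:norm}, with $|\Delta f|$ in place of $|\partial_tu|$.

\begin{theorem}\label{thm:general}
Let $f:\Omega\to Y$ be a Lipschitz map that has a tension bound. Then $f$ has a Hessian in $L^2_{\rm loc}$, and for every nonnegative $\phi\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:reilly}
\int_\Omega\phi\big(|\nabla df|^2+\ip{\Ric}{\pi_f}\big)\dd x\ls\int_\Omega\Big(\phi|\Delta f|^2+e_f\Delta\phi-\ip{\pi_f}{\nabla^2\phi}\Big)\dd x.
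\end{equation}
\end{theorem}

For smooth maps, \eqref{eq:reilly} is the Bochner inequality with the term $\ip{df}{\nabla\Delta f}$ integrated by parts, as in Reilly's formula \cite{Rei77}.

The closest earlier result is due to Freidin \cite{Fre19}. He proved \eqref{eq:bochner} for harmonic maps, without the Hessian term, by expanding spherical averages of $d_Y^2(u(x),u(y))$. Section \ref{sec:defect} uses an expansion of the same kind. Bochner inequalities for the pointwise Lipschitz constant, with the partial Hessian term $|\nabla\,{\rm lip}\,u|^2$, appear in \cite{ZZZ19,MS22,ZZ26,HZZ26}. For special targets, such as Euclidean buildings, one can use the classical Hessian away from a small singular set \cite{GS92}. Chords were used by Alexander and Bishop \cite{AB96} to measure the curvature of curves, and the second difference \eqref{eq:Gh} appears in \cite{BBSW16}. Our new step is to retain, in the expansion, the difference between the energy of $u$ along a short geodesic and the energy of the chord. This difference is of fourth order, and that forces the Hessian to exist.

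\begin{remark}
(1) Both \eqref{eq:bochner} and \eqref{eq:reilly} are equalities for smooth maps into Euclidean space, so their constants are sharp.

(2) The exponent $2$ cannot be improved. Let $Y$ be the Euclidean cone of total angle $2\pi\alpha$, where $\alpha>1$. Let $u(re^{i\vartheta})$ be the point of $Y$ with polar coordinates $(r^\alpha,\alpha\vartheta)$. This is a conformal homeomorphism, hence a harmonic map. Away from the origin it is a branch of $z^\alpha$, so $|\nabla du|$ is a positive multiple of $r^{\alpha-2}$. For any $p>2$, this function is not locally in $L^p$ when $\alpha\ls2-2/p$.

(3) Part (3) of Theorem \ref{thm:main} fails for boundary data that are only Lipschitz, by the Hardy--Littlewood example recalled in \cite{LZZ26}. We do not claim that $C^{1,1}$ is the weakest sufficient condition.

(4) We do not treat $RCD$ sources, since the proof uses the geodesic flow. Nor do we claim that $B$ is quadratic in $V$; the cone $T_{u(x)}Y$ need not be a vector space.
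\end{remark}

Section \ref{sec:prelim} collects the known facts that we use. In Section \ref{sec:curves} we show that bounded second differences converge. Section \ref{sec:defect} contains the fourth order estimate, and Section \ref{sec:bochner} turns it into the Bochner inequality. The boundary is treated in Section \ref{sec:boundary}. The two theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries and notations}\label{sec:prelim}

\subsection{$CAT(0)$ spaces and Lipschitz maps}
We refer to \cite{BH99} and \cite[\S2.1]{KS93}. The distance between two constant speed geodesics of $Y$ is a convex function of the parameter. If $m$ is the midpoint of $Q$ and $R$, then
\begin{equation}\label{eq:CN}
d_Y^2(P,m)\ls\tfrac12d_Y^2(P,Q)+\tfrac12d_Y^2(P,R)-\tfrac14d_Y^2(Q,R).
\end{equation}
Any four points satisfy Reshetnyak's inequality
\begin{equation}\label{eq:Resh}
d_Y^2(P,R)+d_Y^2(Q,S)\ls d_Y^2(P,Q)+d_Y^2(R,S)+2d_Y(Q,R)\,d_Y(S,P).
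\end{equation}
The tangent cone $T_PY$ is taken to be complete. We write its distance as $|v-w|$, and define $\ip vw$ by $|v-w|^2=|v|^2+|w|^2-2\ip vw$. The map $\log_P:Y\to T_PY$ is $1$-Lipschitz, and $|\log_PQ|=d_Y(P,Q)$.

Let $f$ be a locally Lipschitz map from a Riemannian manifold into $Y$. By Kirchheim's theorem \cite{Kir94}, at almost every $x$,
\begin{equation}\label{eq:Kir}
d_Y^2\big(f(\exp_xV),f(\exp_xW)\big)=\pi_f(V-W,V-W)+o(|V|^2+|W|^2).
\end{equation}
Here $\pi_f$ is a quadratic form because \eqref{eq:Resh} gives the parallelogram law. Along almost every geodesic $\gamma$, the squared speed of $f\circ\gamma$ is $\pi_f(\dot\gamma,\dot\gamma)$.

\subsection{The heat flow}
The first item below belongs to the general theory of gradient flows \cite{May98,AGS08}. For the others see \cite[Theorem 1.3, \S1.3 and Theorem 3.4]{ZZ26}; boundedness is recorded in \cite[Lemma 6.1]{LZZ26}.

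\begin{lemma}\label{lem:known}
Let $u$ be as in Theorem \ref{thm:main}.
\begin{itemize}
\item[(1)] For $t\gs0$, $h>0$ and every $v\in W^{1,2}(\Omega,Y)$ with the boundary values of $u^0$,
\begin{equation}\label{eq:EVI}
\int_\Omega\big(d_Y^2(u^{t+h},v)-d_Y^2(u^t,v)\big)\dd x\ls h\big(E[v]-E[u^{t+h}]\big).
\end{equation}
The energy $E[u^t]$ is nonincreasing and right continuous, and
$$E[u^0]-E[u^t]\gs2\int_0^t\!\!\int_\Omega|\partial_su|^2\dd x\dd s.$$
The curve $t\mapsto u^t$ is Lipschitz in $L^2$ on $[t_0,\infty)$ for each $t_0>0$.
\item[(2)] The map $u$ is bounded and locally Lipschitz on $\Omega\times(0,\infty)$.
\item[(3)] For every $P\in Y$, in the sense of distributions,
\begin{equation}\label{eq:sub}
(\Delta-\partial_t)\,d_Y^2(P,u)\gs2e.
\end{equation}
\item[(4)] For every $h>0$, the function $d_Y^2(u(x,t),u(x,t+h))$ is a weak subsolution of the heat equation.
\end{itemize}
\end{lemma}

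\subsection{Integration along geodesics}
For $\theta=(x,V)$, put $\gamma_\theta(r)=\exp_x(rV)$. If $\varphi$ is a function or a map defined on $\Omega$, we write $\varphi_r=\varphi(\gamma_\theta(r))$. If it is defined on $S\Omega$, we write $\varphi_r=\varphi(\dot\gamma_\theta(r))$. The measure $\mu$ is invariant under the geodesic flow and under $V\mapsto-V$. For quadratic forms $\pi$ and $S$,
\begin{equation}\label{eq:moments}
\int\pi(V,V)\dd V=\frac{{\rm tr}\,\pi}n,\qquad\int\pi(V,V)S(V,V)\dd V=\frac{{\rm tr}\,\pi\,{\rm tr}\,S+2\ip\pi S}{c_n}.
\end{equation}
In polar coordinates around $x$ we have ${\rm d}y=\omega r^{n-1}J_r\dd r\dd V$, where $\omega=|\mathbb S^{n-1}|$ and
$$J_r=1-\frac{r^2}6\Ric(V,V)+O(r^3),\qquad\partial_rJ_r=-\frac r3\Ric(V,V)+O(r^2).$$
For small $h$, let $k(r)=\omega^{-1}\int_r^hs^{1-n}\dd s$ if $r<h$, and $k(r)=0$ otherwise. Put $\kappa(r)=\omega r^{n-1}k(r)$. Then
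\begin{equation}\label{eq:kappa}
\int_0^h\kappa\dd r=\frac{h^2}{2n},\qquad\int_0^hr^2\kappa\dd r=\frac{h^4}{4(n+2)}.
\end{equation}
If $\varphi$ is Lipschitz and $\varphi(x)=0$, an integration by parts in $r$ gives
\begin{equation}\label{eq:green}
-\int\ip{\nabla\varphi}{\nabla_yk(d(x,y))}\dd y=\int\Big(\varphi_hJ_h-\int_0^h\varphi_r\,\partial_rJ_r\dd r\Big)\dd V.
\end{equation}

\section{Second differences and the existence of the Hessian}\label{sec:curves}

For a curve $c$ in $Y$, let $m_h(r)$ be the midpoint of $c(r-h)$ and $c(r+h)$, and let $G_h(r)=2h^{-2}d_Y(c(r),m_h(r))$. We use the averages
$$\mathcal M_h\varphi(r)=h^{-2}\int_{-h}^h(h-|s|)\,\varphi(r+s)\dd s.$$
The same symbol denotes this average along the geodesic flow.

\begin{lemma}\label{lem:curve}
Let $c$ be a continuous curve defined near a compact interval $I$. Suppose that $\liminf_{h\to0}\|G_h\|_{L^2(I)}<\infty$. Then for almost every $r\in I$ the limit
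$$a(r)=\lim_{h\to0^+}2h^{-2}\log_{c(r)}m_h(r)$$
exists in $T_{c(r)}Y$. Moreover $G_h(r)\ls\mathcal M_h|a|(r)$ whenever $[r-h,r+h]\subset I$.
\end{lemma}

\begin{proof}
Let $G$ be a weak $L^2(I)$ limit of $G_h$ along a sequence $h\to0$. For $[\alpha,\beta]\subset I$, let $\sigma:[\alpha,\beta]\to Y$ be the constant speed geodesic from $c(\alpha)$ to $c(\beta)$, and put $q=d_Y(c,\sigma)$. Convexity of the distance gives
\begin{equation}\label{eq:chord}
d_Y\big(m_h(r),\sigma(r)\big)\ls\tfrac12\big(q(r-h)+q(r+h)\big).
\end{equation}
Hence $q(r+h)+q(r-h)-2q(r)\gs-h^2G_h(r)$, and so $q''\gs-G$ on $(\alpha,\beta)$ in the sense of distributions. Thus $q''$ is a Radon measure whose negative part has a density $g_{\alpha\beta}\ls G$. Extend $g_{\alpha\beta}$ by zero, and let $g\ls G$ be the supremum of these densities over rational $\alpha,\beta$.

By continuity, $q''\gs-g$ holds for all $\alpha,\beta$. Take $[\alpha,\beta]=[r-h,r+h]$. Then $q$ vanishes at both ends, and $q(r)=d_Y(c(r),m_h(r))$. It follows that
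$$G_h(r)\ls\mathcal M_hg(r).$$

Now let $r$ be a Lebesgue point of $g$. Assume also that, for every rational interval $(\alpha,\beta)$ containing $r$, the symmetric second difference quotient of $q$ at $r$ converges to a limit whose negative part is $g_{\alpha\beta}(r)$. By the differentiation theorem for measures, this holds for almost every $r$. Put $v_h=2h^{-2}\log_{c(r)}m_h(r)$. Then $\limsup|v_h|\ls g(r)$, so $v_h\to0$ if $g(r)=0$.

Suppose that $g(r)>0$, and let $0<\epsilon<1$. Choose rational $\alpha<r<\beta$ with $g_{\alpha\beta}(r)>(1-\epsilon)g(r)$. By \eqref{eq:chord},
$$d_Y\big(m_h(r),\sigma(r)\big)\ls q(r)-\tfrac12h^2g_{\alpha\beta}(r)+o(h^2).$$
In particular $q(r)>0$. Let $\xi\in T_{c(r)}Y$ be the unit vector pointing to $\sigma(r)$. Since $\log_{c(r)}$ is $1$-Lipschitz,
$$d_Y\big(m_h(r),\sigma(r)\big)\gs\big|\tfrac12h^2v_h-q(r)\xi\big|\gs q(r)-\tfrac12h^2\ip{v_h}\xi.$$
Hence $\liminf\ip{v_h}\xi\gs(1-\epsilon)g(r)$, and therefore
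$$\limsup_{h\to0}|v_h-g(r)\xi|^2\ls2\epsilon\,g(r)^2.$$
As $\epsilon$ is arbitrary, $v_h$ is a Cauchy family. Its limit has norm $g(r)$.
\end{proof}

\begin{corollary}\label{cor:hessian}
Let $f:\Omega\to Y$ be continuous, and suppose that $G_h$ is bounded in $L^2_{\rm loc}(S\Omega)$ as $h\to0$. Then $f$ has a Hessian in $L^2_{\rm loc}$. For almost every $\theta$ and every $h$ with $\gamma_\theta([-h,h])\subset\Omega$,
\begin{equation}\label{eq:domination}
G_h(\theta)\ls\mathcal M_h|B|(\theta).
\end{equation}
Suppose instead that $f$ depends continuously on a parameter $t$, and that the bound holds in $L^2_{\rm loc}({\rm d}\mu\dd t)$. Then these conclusions hold for almost every $t$, and $G_h\to|B|$ in $L^2_{\rm loc}({\rm d}\mu\dd t)$.
\end{corollary}

\begin{proof}
By Fatou's lemma and the invariance of $\mu$, Lemma \ref{lem:curve} applies to every compact segment in $\Omega$ of almost every geodesic. So $B(\theta)$ exists for almost every $\theta$, and \eqref{eq:domination} holds. By Fatou's lemma again, $|B|\in L^2_{\rm loc}$. Then $\mathcal M_h|B|\to|B|$ in $L^2_{\rm loc}$, and \eqref{eq:domination} allows us to use dominated convergence. The same argument applies with a parameter.
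\end{proof}

\section{The energy defect along short geodesics}\label{sec:defect}

Let $u$ be as in Theorem \ref{thm:main}. At each time we put $\Pi(x,V)=\pi_x(V,V)$ and define the \emph{defect}
$$\delta_h=h\int_0^h\Pi_r\dd r-d_Y^2(u_0,u_h).$$
Subscripts refer to the points $\gamma_\theta(0)$ and $\gamma_\theta(h)$. By the Cauchy--Schwarz inequality, $\delta_h\gs0$ almost everywhere. In this section, integrals without a stated measure are taken against ${\rm d}\mu\dd t$. For $\phi\in C_c^\infty(\Omega\times(0,\infty))$, set
$$\mathcal B(\phi)=\int\Big(\tfrac12e\Delta\phi+\ip\pi{\nabla^2\phi}+\tfrac32e\,\partial_t\phi-2\phi\ip\Ric\pi\Big).$$

\begin{proposition}\label{prop:defect}
If $\phi\gs0$, then
$$\limsup_{h\to0}\frac{12c_n}{h^4}\int\phi\,\delta_h\ls\mathcal B(\phi).$$
\end{proposition}

\begin{proof}
Let $F(x,y,t)=d_Y^2(u(x,t),u(y,t))$. We first claim that
\begin{equation}\label{eq:twopoint}
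(\Delta_x+\Delta_y-\partial_t)F\gs2e(x,t)+2e(y,t).
\end{equation}
Indeed, $d_Y^2(u(x,t),u(y,s))$ satisfies \eqref{eq:sub} in $(x,t)$ and in $(y,s)$. Add the two inequalities and test with $W(x,y,\frac{t+s}2)\zeta(t-s)$, where $W$ and $\zeta$ are smooth and nonnegative. The operator $\partial_t+\partial_s$ annihilates $\zeta(t-s)$. Letting $\zeta$ tend to the Dirac mass proves the claim.

Since $F$ is locally Lipschitz and $e$ is locally bounded, \eqref{eq:twopoint} may be tested with nonnegative $W^{1,1}$ functions of compact support. We take
$$W=\Phi\,k(d(x,y)),\qquad\Phi=\tfrac12\big(\phi(x,t)+\phi(y,t)\big).$$
Write $F_r=d_Y^2(u_0,u_r)$, $\Phi_r=\frac12(\phi_0+\phi_r)$ and $\dot\phi_r=\partial_r\phi_r$. Using the symmetry in $x$ and $y$, and \eqref{eq:green}, we obtain
\begin{equation}\label{eq:five}
I_1+I_2+I_3+I_4\gs I_5,
\end{equation}
where
\begin{align*}
I_1&=2\int\Phi_hF_hJ_h,&
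I_2&=-2\int\!\!\int_0^h\Phi_rF_r\,\partial_rJ_r\dd r,\\
I_3&=-\int\!\!\int_0^h(\dot\phi_r-\dot\phi_0)F_rJ_r\dd r,&
I_4&=\int\!\!\int_0^h(\Delta\phi+\partial_t\phi)_0\,F_r\,\kappa J_r\dd r,\\
I_5&=4\int\!\!\int_0^he_0\,\Phi_r\,\kappa J_r\dd r.
\end{align*}
Here $I_1+I_2$ comes from $\Phi(\Delta_x+\Delta_y)k$. The term $I_3$ comes from $\ip{\nabla\phi(x)}{\nabla_xk}+\ip{\nabla\phi(y)}{\nabla_yk}$, since $\omega r^{n-1}k'(r)=-1$.

We expand each term to order $h^4$. With ${\rm Scal}$ the scalar curvature, put
\begin{gather*}
\mathsf E=\int\phi e,\qquad\mathsf L=\int e\Delta\phi,\qquad\mathsf T=\int e\,\partial_t\phi,\qquad\mathsf S=\int\phi e\,{\rm Scal},\\
\mathsf H=\mathsf L+2\int\ip\pi{\nabla^2\phi},\qquad\mathsf R=\mathsf S+2\int\phi\ip\Ric\pi.
\end{gather*}
By \eqref{eq:Kir}, $r^{-2}F_r\to\Pi$ in $L^1_{\rm loc}$. So \eqref{eq:moments} and \eqref{eq:kappa} give, up to errors $o(h^4)$,
\begin{gather*}
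I_2=\frac{h^4}{6c_n}\mathsf R,\qquad I_3=-\frac{h^4}{4c_n}\mathsf H,\qquad I_4=\frac{h^4}{4c_n}(\mathsf L+\mathsf T),\\
I_5=\frac{2h^2}n\mathsf E+\frac{h^4}{c_n}\Big(\frac{\mathsf L}4-\frac{\mathsf S}6\Big),\qquad I_1=2\int\Phi_hF_h-\frac{h^4}{3c_n}\mathsf R.
\end{gather*}
In the last integral we insert $F_h=h\int_0^h\Pi_r\dd r-\delta_h$. The invariance of $\mu$ moves the derivatives onto $\phi$:
\begin{align*}
h\int\!\!\int_0^h\Phi_h\Pi_r\dd r
&=h\int\Pi\int_0^h\frac{\phi_{-r}+\phi_{h-r}}2\dd r\\
&=\int\Pi\Big(h^2\phi+\frac{h^4}6\nabla^2\phi(V,V)\Big)+O(h^5)
=\frac{h^2}n\mathsf E+\frac{h^4}{6c_n}\mathsf H+O(h^5).
\end{align*}
Reversing the geodesic shows that $\int\Phi_h\delta_h=\int\phi\,\delta_h$. The terms of order $h^2$ in \eqref{eq:five} cancel, and we are left with
$$2\int\phi\,\delta_h\ls\frac{h^4}{c_n}\Big(\frac{\mathsf H}{12}+\frac{\mathsf T}4-\frac{\mathsf R-\mathsf S}6\Big)+o(h^4)=\frac{h^4}{6c_n}\mathcal B(\phi)+o(h^4).\qedhere$$
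\end{proof}

\begin{corollary}\label{cor:main}
For almost every $t$, the map $u^t$ has a Hessian in $L^2_{\rm loc}$. For every $\phi\gs0$,
\begin{equation}\label{eq:master}
c_n\int\phi|B|^2\ls\mathcal B(\phi).
\end{equation}
\end{corollary}

\begin{proof}
We split a geodesic segment at its midpoint. By \eqref{eq:CN},
\begin{align*}
(\delta_{2h})_{-h}-2(\delta_h)_{-h}-2\delta_h
&=2d_Y^2(u_0,u_{-h})+2d_Y^2(u_0,u_h)-d_Y^2(u_{-h},u_h)\\
&\gs4d_Y^2(u_0,m_h)=h^4G_h^2.
\end{align*}
Let $\mathcal D(h)=\int\phi\,\delta_h$. Proposition \ref{prop:defect} shows that $\delta_h$ is $O(h^4)$ in $L^1_{\rm loc}$. Shifting $\phi$ by $h$ along the geodesic flow therefore changes these integrals by $O(h^5)$, and we get
$$\mathcal D(2h)\gs4\mathcal D(h)+h^4\int\phi\,G_h^2-O(h^5).$$
In particular $G_h$ is bounded in $L^2_{\rm loc}$, and Corollary \ref{cor:hessian} applies. Let $\ell=\liminf h^{-4}\mathcal D(h)$, which is finite. Then $16\ell\gs4\ell+\int\phi|B|^2$, while $12c_n\ell\ls\mathcal B(\phi)$ by Proposition \ref{prop:defect}.
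\end{proof}

\section{The Bochner inequality}\label{sec:bochner}

\subsection{Inner variations}
Let $\tilde\pi$ be the quadratic form \eqref{eq:Kir} of $u$ as a map on space-time. Its spatial part is $\pi$, and $\tilde\pi(\partial_t,\partial_t)=|\partial_tu|^2$. Let $\Xi=\xi+\eta\,\partial_t$ be a smooth vector field supported in a compact set $K\times[a,b]\subset\Omega\times(0,\infty)$, and let $\Theta_\epsilon$ be its flow. A change of variables gives
\begin{align*}
\mathcal V(\Xi)&:=\frac{\rm d}{{\rm d}\epsilon}\Big|_{\epsilon=0}\int_a^bE\big[u\circ\Theta_\epsilon(\cdot,t)\big]\dd t\\
&\phantom{:}=\iint\Big(2\ip\pi{\nabla\xi}+2\tilde\pi(\partial_t,\nabla\eta)-e\,({\rm div}\,\xi+\partial_t\eta)\Big)\dd x\dd t.
\end{align*}

\begin{lemma}\label{lem:inner}
We have $\mathcal V(\Xi)=-2\iint\tilde\pi(\partial_t,\Xi)\dd x\dd t$. In particular, for $\phi\in C_c^\infty(\Omega\times(0,\infty))$,
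\begin{equation}\label{eq:noether}
\iint\Big(2\phi|\partial_tu|^2-2\ip\pi{\nabla^2\phi}+e\Delta\phi-e\,\partial_t\phi\Big)\dd x\dd t=0.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda>0$. Apply \eqref{eq:EVI} with $h=\lambda\epsilon$ and $v=u\circ\Theta_\epsilon(\cdot,t)$, and integrate over $[a,b]$. The integrand on the left is nonnegative outside $K$. So by \eqref{eq:Kir}, the left side is at least
$$\epsilon^2\int_a^b\!\!\int_K\big(\lambda^2|\partial_tu|^2-2\lambda\tilde\pi(\partial_t,\Xi)\big)\dd x\dd t+o(\epsilon^2).$$
Since the energy is nonincreasing, the right side is at most $h\big(\epsilon\mathcal V(\Xi)+o(\epsilon)+hE[u^0]\big)$. Divide by $\lambda\epsilon^2$, let $\epsilon\to0$, and then let $\lambda\to0$. This gives $\mathcal V(\Xi)\gs-2\iint\tilde\pi(\partial_t,\Xi)$. Replacing $\Xi$ by $-\Xi$ gives equality. For \eqref{eq:noether}, take $\xi=-\nabla\phi$ and $\eta=\phi$; the mixed terms cancel.
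\end{proof}

\subsection{Comparison of two maps}
Let $f,v$ be locally Lipschitz maps from an $m$-dimensional Riemannian manifold $N$ into $Y$, and let $w=d_Y(f,v)$. For nonnegative $\phi\in C_c^\infty(N)$, put
$$Q_h(f,v)=\frac m{h^2}\int_{SN}\phi_0\big(d_Y^2(v_0,f_h)-w_0^2\big)\dd\mu.$$

\begin{lemma}\label{lem:two}
As $h\to0$, the following hold.
\begin{itemize}
\item[(1)] $Q_h(f,v)\gs\int_N\phi\,e_f-m\int_{SN}\phi\,w\,G^f_h\dd\mu-o(1)$.
\item[(2)] $Q_h(f,v)+Q_h(v,f)\ls\int_N\big(\phi(e_f+e_v-|\nabla w|^2)+\frac12w^2\Delta\phi\big)+o(1)$.
\item[(3)] If $w$ has compact support, then
$$\int_N(e_v-e_f)\gs-2m\liminf_{h\to0}\int_{SN}w\,G_h^f\dd\mu.$$
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:CN},
$$\tfrac12d_Y^2(v_0,f_h)+\tfrac12d_Y^2(v_0,f_{-h})\gs d_Y^2(v_0,m_h)+\tfrac14d_Y^2(f_h,f_{-h}).$$
Also $d_Y^2(v_0,m_h)\gs w_0^2-h^2w_0G_h^f$. With \eqref{eq:Kir}, this proves (1).

By \eqref{eq:Resh},
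\begin{multline*}
d_Y^2(v_0,f_h)+d_Y^2(f_0,v_h)-2w_0^2\\
\ls d_Y^2(f_0,f_h)+d_Y^2(v_0,v_h)-(w_h-w_0)^2+w_h^2-w_0^2.
\end{multline*}
Multiply by $\phi_0$ and integrate. Since $\int\phi_0(w_h^2-w_0^2)\dd\mu=\int w_0^2(\phi_{-h}-\phi_0)\dd\mu$, we obtain (2).

For (3), take $\phi=1$ near the support of $w$. Reversing geodesics gives
$$Q_h(f,v)-Q_h(v,f)=\frac m{h^2}\int_{SN}(\phi_h-\phi_0)\,d_Y^2(f_0,v_h)\dd\mu.$$
This is $O(h)$, because $f=v$ near the set where $\phi$ varies. Now combine (1) and (2).
\end{proof}

\subsection{The inequalities for the flow}

\begin{proposition}\label{prop:bochner}
The flow satisfies \eqref{eq:bochner}, and $|\partial_tu|\ls n\int|B|\dd V$ almost everywhere. For almost every $t$ and all nonnegative $\phi\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:slice}
c_n\int_{S\Omega}\phi|B|^2\dd\mu\ls\int_\Omega\Big(3\phi|\partial_tu|^2+2e\Delta\phi-2\ip\pi{\nabla^2\phi}-2\phi\ip\Ric\pi\Big)\dd x.
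\end{equation}
\end{proposition}

\begin{proof}
Add one half of the left side of \eqref{eq:noether} to the right side of \eqref{eq:master}. This gives
$$\iint\phi\Big(c_n\int|B|^2\dd V-|\partial_tu|^2+2\ip\Ric\pi\Big)\dd x\dd t\ls\iint e\,(\Delta+\partial_t)\phi\dd x\dd t,$$
which is \eqref{eq:bochner}. Adding three halves instead removes the term with $\partial_t\phi$. The result is \eqref{eq:slice} integrated in time. Test functions of product form, and a countable dense family of functions $\phi$, then give \eqref{eq:slice} for almost every $t$.

For the remaining assertion, take $\Xi=\phi\,\partial_t$ with $\phi\gs0$. Apply Lemma \ref{lem:two}(3) to $f=u^t$ and $v=u\circ\Theta_\epsilon(\cdot,t)$, and integrate in $t$:
$$\epsilon\mathcal V(\Xi)+o(\epsilon)\gs-2n\iint d_Y(u,u\circ\Theta_\epsilon)\,|B|\dd\mu\dd t.$$
Divide by $\epsilon$ and let $\epsilon\to0^+$. By Lemma \ref{lem:inner},
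$$\iint\phi|\partial_tu|^2\dd x\dd t\ls n\iint\phi|\partial_tu|\,|B|\dd\mu\dd t.$$
Since $\phi$ is arbitrary, the pointwise inequality follows.
\end{proof}

\section{Estimates up to the boundary}\label{sec:boundary}

In this section $\Sigma=\partial\Omega$ is smooth, and the boundary map $\psi$ is of class $C^{1,1}$. Fix $t_0>0$. The constants $C$ depend on $\Omega$, $\psi$, $u^0$ and $t_0$.

Let $\rho=d(\cdot,\Sigma)$. Choose a smooth collar $U=\{\rho<\rho_0\}\cong\Sigma\times(0,\rho_0)$, with projection $p:U\to\Sigma$. We put
$$\Psi=\psi\circ p,\qquad w=d_Y(u,\Psi).$$
Then $w(\cdot,t)$ has zero trace on $\Sigma$. The image under $p$ of a geodesic $\gamma_\theta(r)$ stays within $Cr^2$ of the geodesic of $\Sigma$ with the same initial velocity. Since $\psi$ is Lipschitz and midpoints depend on the endpoints in a Lipschitz way, it follows that $G_h^\Psi\ls C$.

\subsection{The Lipschitz estimate}

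\begin{lemma}\label{lem:barrier}
For $t\gs t_0/2$ we have $|\partial_tu|\ls C$ on $\Omega$ and $w\ls C\rho$ on $U$.
\end{lemma}

\begin{proof}
The subsolution in Lemma \ref{lem:known}(4) has zero lateral boundary values. Its $L^1$ norm at time $t_0/4$ is at most $Ch^2$. Comparison with the Dirichlet heat semigroup gives $d_Y^2(u^t,u^{t+h})\ls Ch^2$ on $\Omega$ for $t\gs t_0/2$. This is the first assertion.

By \eqref{eq:sub}, for almost every $t\gs t_0/2$ and all $P$ in the separable set $\Psi(U)$,
$$\Delta\,d_Y^2(P,u^t)\gs2e-C\,d_Y(P,u^t).$$
Take $P=\Psi(x)$ and test with $k(d(x,\cdot))$. Use \eqref{eq:green} for $\varphi=d_Y^2(P,u^t)-w^2(x)$, noting that $\varphi_r=O(r)$ and $J_r=1+O(r^2)$. Then multiply by a nonnegative $\phi\in C_c^\infty(U)$ and integrate in $x$. By \eqref{eq:kappa},
$$Q_h(u^t,\Psi)\gs\int\phi\,(e-Cw)-o(1).$$
Lemma \ref{lem:two}(1) gives $Q_h(\Psi,u^t)\gs\int\phi(e_\Psi-Cw)-o(1)$. Hence Lemma \ref{lem:two}(2) yields
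$$\tfrac12\Delta w^2\gs|\nabla w|^2-Cw\quad\text{on }U.$$
Thus $\Delta\sqrt{w^2+\epsilon}\gs-C$ for every $\epsilon>0$, and so $\Delta w\gs-C$. The function $w$ is bounded and vanishes on $\Sigma$. For suitable $C_1$ and $C_2$, the maximum principle gives $w\ls C_1(1-\exp(-C_2\rho))$. By continuity this holds for all $t\gs t_0/2$.
\end{proof}

\begin{proposition}\label{prop:lip}
The map $u$ is Lipschitz on $\overline\Omega\times[t_0,\infty)$.
\end{proposition}

\begin{proof}
Let $t\gs t_0$ and suppose that $s=\rho(x)$ is small. Consider the cylinder $Z=B_{s/2}(x)\times(t-s^2,t+s^2)$ and the point $P=\Psi(x)$. By Lemma \ref{lem:barrier}, $d_Y(P,u)\ls Cs$ on $Z$. Testing \eqref{eq:sub} with a cutoff function shows that the average of $e$ over the concentric cylinder of half the size is at most $C$.

By Proposition \ref{prop:bochner}, $|\nabla du|^2\gs0$ and $(\Delta-\partial_t)e\gs-Ce$. The parabolic mean value inequality now gives $e\ls C$ near $(x,t)$. Away from $\Sigma$, the same argument applies on cylinders of a fixed size, because $u$ is bounded. So $e+|\partial_tu|^2\ls C$ on $\Omega\times[t_0,\infty)$. As $\Sigma$ is smooth, the assertion follows.
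\end{proof}

\subsection{The tangential energy}
Fix $t\gs t_0$. For $0<\rho<\rho_0$, let $T(\rho)$ be the energy of the restriction of $u^t$ to the hypersurface at distance $\rho$ from $\Sigma$. For almost every $\rho$, it is the integral of $e-\pi(\nabla\rho,\nabla\rho)$ over that hypersurface. Let $T_0$ be the energy of $\psi$ on $\Sigma$.

\begin{lemma}\label{lem:tangential}
We have $T(\rho)\gs T_0-C\rho$ and
$$\int_0^{\rho_0}|T(\rho)-T_0|\,\frac{{\rm d}\rho}\rho\ls C.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:two}(3) on $\Sigma$, with $f=\psi$ and $v=u^t(\cdot,\rho)$. The distance between these maps is at most $C\rho$, and the metrics of the two hypersurfaces differ by $O(\rho)$. This proves the first inequality.

For the second, \eqref{eq:EVI} and Lemma \ref{lem:barrier} show that
\begin{equation}\label{eq:slope}
E[v]-E[u^t]\gs-C\int_\Omega d_Y(u^t,v)\dd x
\end{equation}
for all $v$ with boundary values $\psi$. Let $\eta=\eta(\rho)\gs0$ be Lipschitz, with compact support in $(0,\rho_0)$. Let $v$ be the point at the fraction $\epsilon\eta$ of the geodesic from $u^t$ to $\Psi$.

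By convexity of the distance, the tangential energy of $v$ at height $\rho$ is at most
$$(1-\epsilon\eta)T(\rho)+\epsilon\eta\,(T_0+C\rho).$$
Along each normal segment $\Psi$ is constant. Put $b=1-\epsilon\eta$, and let a prime denote $\partial_\rho$. Triangle comparison with vertex $\Psi$ gives
\begin{align*}
|\partial_\rho v|^2&\ls b^2|\partial_\rho u|^2+b'(bw^2)'\\
&=|\partial_\rho u|^2-2\epsilon\big(\eta|\partial_\rho u|^2+\eta'ww'\big)+O(\epsilon^2).
\end{align*}
We insert these bounds in \eqref{eq:slope}, use $|\partial_\rho u|\gs|w'|$, and let $\epsilon\to0$:
\begin{equation}\label{eq:hardy}
\int_0^{\rho_0}\eta\,(T-T_0)\dd\rho\ls\int_U\big(C\eta\rho-2\eta\,w'^2-2\eta'ww'\big)\dd x.
\end{equation}

Take $\eta=\chi/\rho$, where $\chi$ vanishes near $0$, increases to $1$ on $[s,2s]$, and decreases to $0$ on $[\rho_0/2,3\rho_0/4]$. The functions $q=w/\rho$ and $w'$ are bounded, by Lemma \ref{lem:barrier} and Proposition \ref{prop:lip}. Moreover
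\begin{align*}
-2\eta\,w'^2-2\eta'ww'&=-\chi\,(q^2)'-2\chi\rho\,q'^2-2\chi'qw'\\
&\ls-\chi\,(q^2)'+C|\chi'|.
\end{align*}
After an integration by parts in $\rho$, the right side of \eqref{eq:hardy} is bounded independently of $s$. Let $s\to0$. Since $T$ is bounded and $T-T_0\gs-C\rho$, the second inequality follows.
\end{proof}

\begin{proposition}\label{prop:global}
For almost every $t\gs t_0$, we have $\int_{S\Omega}|B|^2\dd\mu\ls C$.
\end{proposition}

\begin{proof}
Choose a smooth $\beta\gs0$ supported in $[1,2]$ with $\int\beta=1$, and put $\beta_s(\rho)=s^{-1}\beta(\rho/s)$. For $0<2s<\epsilon<\rho_0/2$, define $\phi=\phi(\rho)$ by
$$\phi''=\epsilon^{-1}(\beta_s-\beta_\epsilon),\qquad\phi(0)=\phi'(0)=0.$$
Then $\phi$ is nondecreasing and vanishes for $\rho\ls s$. For $\rho\gs2\epsilon$ it equals a constant in $[1/2,2]$, and we extend it to $\Omega$ by that constant. Since $\int\phi''\dd\rho=0$ and $e\ls C$,
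\begin{align*}
\int_\Omega\big(e\Delta\phi-\ip\pi{\nabla^2\phi}\big)\dd x
&\ls\int_0^{\rho_0}\phi''\,(T-T_0)\dd\rho+C\int_0^{\rho_0}\phi'\dd\rho\\
&\ls\frac C\epsilon\int_s^{2s}|T-T_0|\,\frac{{\rm d}\rho}\rho+C.
\end{align*}
In the last step, the contribution of $\beta_\epsilon$ was bounded by using $T-T_0\gs-C\rho$. By Lemma \ref{lem:tangential}, the last integral tends to zero as $s\to0$. The other terms on the right of \eqref{eq:slice} are bounded, by Proposition \ref{prop:lip}. Hence the integral of $|B|^2$ over $\{\rho>2\epsilon\}$ is at most $C$. Finally let $\epsilon\to0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The Hessian exists and is locally square integrable by Corollary \ref{cor:main}. Proposition \ref{prop:bochner} gives $|\partial_tu|^2\ls n^2\int|B|^2\dd V$. Since $c_n-n^2=2n$, the inequalities in (1) follow from \eqref{eq:norm}. Part (2) is contained in Proposition \ref{prop:bochner}. Parts (3) and (4) follow from Propositions \ref{prop:lip} and \ref{prop:global}.
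\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $u$ be the flow starting from $f$, and put $\tau=|\Delta f|$. We shall let $t\to0$ in \eqref{eq:slice}. Norms are taken in $L^2(\Omega)$.

First, $E[u^t]\to E[f]$. For a bounded continuous nonnegative tensor $S$, the functional $v\mapsto\int\ip S{\pi_v}$ is lower semicontinuous under $L^2$ convergence \cite[\S1]{KS93}. Applying this to $S$ and to $Cg-S$, we see that $\pi_{u^t}\to\pi_f$ as distributions.

Next, put
$$A_t=\frac1t\int_0^t\big\||\partial_su|\big\|^2\dd s,\qquad\tau_t=\frac{d_Y(f,u^t)}t\ls\frac1t\int_0^t|\partial_su|\dd s.$$
Then $\|\tau_t\|^2\ls A_t$. By Lemma \ref{lem:known}(1) and the definition of a tension bound,
$$A_t\ls\frac{E[f]-E[u^t]}{2t}\ls\frac1t\int_0^t\!\!\int_\Omega\tau\,|\partial_su|\dd x\dd s.$$
Consequently
\begin{equation}\label{eq:speed}
\frac1t\int_0^t\big\||\partial_su|-\tau\big\|^2\dd s\ls\|\tau\|^2-A_t.
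\end{equation}
In particular $\tau_t$ is bounded in $L^2$. By \eqref{eq:EVI}, every $v$ with the boundary values of $f$ satisfies
$$E[v]-E[u^t]\gs-2\int_\Omega\tau_t\,d_Y(f,v)\dd x.$$
So every weak limit of $\tau_t$ as $t\to0$ is a tension bound for $f$. Since $\tau$ has least norm, $\liminf A_t\gs\|\tau\|^2$. By \eqref{eq:speed}, there are times $t_j\to0$ at which \eqref{eq:slice} holds and $|\partial_tu|\to\tau$ in $L^2$. Along this sequence the right side of \eqref{eq:slice} converges to
$$\mathcal R(\phi)=\int_\Omega\Big(3\phi\tau^2+2e_f\Delta\phi-2\ip{\pi_f}{\nabla^2\phi}-2\phi\ip\Ric{\pi_f}\Big)\dd x.$$

Let $B_j$ be the Hessian of $u^{t_j}$. Choose a nonnegative $\chi\in C_c^\infty(\Omega)$ equal to $1$ near the support of $\phi$. For small $h$, \eqref{eq:domination} and Jensen's inequality give
$$\int\phi\,\big(G_h^{u^{t_j}}\big)^2\dd\mu\ls\int(\phi+Ch\chi)\,|B_j|^2\dd\mu.$$
For fixed $h$, we have $G_h^{u^{t_j}}\to G_h^f$ in $L^2_{\rm loc}$, because $u^{t_j}\to f$ in $L^2$. Hence
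$$c_n\int\phi\,(G_h^f)^2\dd\mu\ls\mathcal R(\phi)+Ch\,\mathcal R(\chi).$$
By Corollary \ref{cor:hessian}, $f$ has a Hessian $B$ in $L^2_{\rm loc}$. Letting $h\to0$ gives $c_n\int\phi|B|^2\dd\mu\ls\mathcal R(\phi)$, which is \eqref{eq:reilly}.
\end{proof}

\end{document}
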